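\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notations}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sg}{\varsigma}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathsf E}
\newcommand{\bn}{\mathbf n}
\newcommand{\dist}{\operatorname{dist}}

\title[Invariant tori for the Gross-Pitaevskii equation]
{Quasi-periodic and almost periodic solutions of the
Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

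\begin{document}

\begin{abstract}
We superpose standing waves which concentrate on distant circles, and
correct the sum into an exact solution of the cubic Gross-Pitaevskii
equation on $\R^2$ or $\R^3$. This gives invariant tori of every finite
dimension, and of infinite dimension, in the Schwartz class. No external
parameter is added to the equation and the nonlinearity is not smoothed.
\end{abstract}

\maketitle

\section{Introduction}

We study the equation
\begin{equation}\label{GP}
i\partial_tu=Hu+\sigma|u|^2u,\qquad H=-\Delta+|x|^2,\qquad
(t,x)\in\R\times\R^d,
\end{equation}
where $d\in\{2,3\}$, and $\sigma=1$ (defocusing) or $\sigma=-1$
(focusing). It models a Bose-Einstein condensate in a harmonic trap.
All solutions of the linear equation are periodic. We ask whether the
nonlinearity alone can create solutions with many, or infinitely many,
independent frequencies.

\begin{defi}(Invariant torus)
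Let $1\le b\le\infty$ and $\T=\R/2\pi\Z$. An invariant torus of dimension
$b$ with frequencies $\omega\in\R^b$ is a continuous injective map
$U:\T^b\to\mathcal S(\R^d)$ such that the $\omega_j$ are rationally
independent and $t\mapsto U(\ph-t\omega)$ solves \eqref{GP} for every
$\ph\in\T^b$.
\end{defi}

These solutions are quasi-periodic if $b<\infty$. If $b=\infty$, they are
almost periodic and not quasi-periodic.

\begin{nota}
Let $\HH^s$ be the domain of $H^{s/2}$. Then $\bigcap_s\H^s=\mathcal S$,
the spaces $\HH^{2l}$, $l\ge1$, are algebras, and $\HH^2\subset L^\infty$.
We write $x_1+ix_2=r\e^{i\theta}$ and $L=-i\partial_\theta$. For
$k\in\Z^b$ we set $|k|=\sum|k_j|$ and $[k]=\sum k_j$, and $(\mathbf 1_j)$
is the canonical basis of $\Z^b$. Finally, $\psi_n$ is the positive
multiple of $(x_1+ix_2)^n\e^{-|x|^2/2}$ with $\|\psi_n\|_{L^2}=1$. Thus
$H\psi_n=(2n+d)\psi_n$, $L\psi_n=n\psi_n$, and Stirling's formula gives
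\[
c_n:=\|\psi_n\|_{L^4}^4\sim n^{-1/2},\qquad
\|\psi_n\|_{L^\infty}^2\sim n^{-1/2},
\]
where $\sim$ means that the ratio is bounded above and below.
\end{nota}

We begin with finitely many frequencies.

\begin{theo}\label{thmfinite}
Let $b\in\N^*$, $s\ge0$ and $0<\delta<1$. There are integers
$n_1<\dots<n_b$, numbers $\kappa_j>0$ and a compact set
$\Lambda\subset[1,2]^b$ of measure at least $1-\delta$ such that, for
every $\xi\in\Lambda$, equation \eqref{GP} has an invariant torus $U$ of
dimension $b$ with frequencies
\begin{equation}\label{freq}
\omega_j=2n_j+d+\nu_j,\qquad \nu_j=\sigma\kappa_j\xi_j .
\end{equation}
The map $U:\T^b\to\HH^s$ is real analytic and
$\sup_\ph\|U(\ph)\|_{\HH^s}\le\delta$.
\end{theo}

To leading order, the corresponding solutions are
\begin{equation}\label{ansatz}
\sum_ja_j\e^{i(\ph_j-\omega_jt)}\psi_{n_j}(x),\qquad
a_j=(\kappa_j\xi_j/c_{n_j})^{1/2}.
\end{equation}
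The term of index $j$ concentrates on the circle $r=\sqrt{n_j}$ of the
plane $(x_1,x_2)$, and its mass determines its frequency shift $\nu_j$.
Using infinitely many circles, we obtain our main result.

\begin{theo}\label{thminfinite}
Let $s\ge0$ and $0<\delta<1$. There are integers $n_1<n_2<\cdots$,
numbers $\kappa_j>0$ and a compact set $\Lambda\subset[1,2]^{\N^*}$ of
product Lebesgue measure at least $1-\delta$ such that, for every
$\xi\in\Lambda$, equation \eqref{GP} has an invariant torus $U$ of
infinite dimension with frequencies \eqref{freq}, and
$\sup_\ph\|U(\ph)\|_{\HH^s}\le\delta$. Moreover
\[
U(\ph)=\sum_{j\ge1}\big(a_j\e^{i\ph_j}\psi_{n_j}
+w_j(\ph_1,\dots,\ph_j)\big),\qquad \|w_j\|_{L^2}\le a_j^2,
\]
and the series converges in $\mathcal S(\R^d)$, uniformly in $\ph$.
\end{theo}

Infinite dimensional tori for nonlinear Schr\"odinger equations were
constructed by J.~Bourgain \cite{B96,B05} and J.~P\"oschel \cite{Po}, in
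one space dimension, with a potential which supplies infinitely many free
parameters. Removing these parameters is a long-standing problem of KAM
theory. J.~Bernier, B.~Gr\'ebert and T.~Robert \cite{BGR} solved it on
the circle, by raising the dimension of a KAM torus one unit at a time.
We follow them in this respect. In higher dimension, finite dimensional
tori without parameters are known on $\T^d$, see \cite{GXY,PP,Wa}.

For the harmonic oscillator, S.~Kuksin \cite{Ku}, and B.~Gr\'ebert and
L.~Thomann \cite{GT}, obtained finite dimensional tori when $d=1$, with
parameters in the potential. B.~Gr\'ebert and \'E.~Paturel treated a
model with a regularizing nonlinearity for $d=2$ \cite{GP1}, and linear
reducibility for all $d$ \cite{GP2}. To our knowledge, the only tori
known for \eqref{GP} itself came from its symmetries, and Theorem
\ref{thminfinite} gives the first infinite dimensional tori for a
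nonlinear Schr\"odinger equation without parameters which are not
inherited from a one dimensional problem. For the opposite question of
the growth of Sobolev norms, see \cite{Ch,SZZ}, and \cite{Chen} on $\T^2$.

Our starting point is an idea of L.~Thomann \cite{Th}, who builds on
\cite{BZ} and on unpublished work of N.~Burq, P.~G\'erard and
N.~Tzvetkov. A nonlinear quasimode on a circle has a frequency which is
tuned by its mass, and quasimodes on disjoint circles can be added. In
\cite{Th}, two circles give projective instability on logarithmic time
scales. Here the masses of the circles replace the external parameters,
much as for the weakly coupled oscillators of \cite{FSW}.

The difficulty is that the linearized equation is strongly resonant. The
circles have normal frequencies in common, and a single circle has
unstable modes \cite{GGT}. We do not try to separate these frequencies.
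We attach every mode to one circle and rotate it with the phase of this
circle, so that the resonances enter the normal form. Such rotations go
back to \cite{El} and are used in \cite{PP}, as is the conservation of
momentum. When a circle is added, we attach to it \emph{all} the modes of
high energy. Each very small divisor of low order then involves a mode of
low energy, and such a mode hardly sees the new circle. The Newton and
reducibility steps are otherwise classical.

\medskip
We now write the equation of a torus. Let $b<\infty$,
$\bn=(n_1,\dots,n_b)$, let $\omega$ be given by \eqref{freq}, and set
$D=-i\omega\cdot\partial_\ph$. We say that
$U=\sum_kU_k(x)\e^{ik\cdot\ph}$ is \emph{admissible} if
\[
U_k=0\ \text{ unless }[k]=1,\qquad LU_k=(k\cdot\bn)U_k .
\]
Let $\vartheta$ be the reflection $\theta\mapsto-\theta$ and
$\tilde U(\ph)=U(-\ph)\circ\vartheta$. We say that $U$ is \emph{real} if
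$\tilde U=\overline U$ whenever $\ph$ and $\xi$ are real. For such a
function, $U(\ph-t\omega)$ solves \eqref{GP} as soon as
\begin{equation}\label{hull}
F(U):=(H-D)U+\sigma U^2\tilde U=0 .
\end{equation}
This equation is holomorphic in $(U,\xi)$. Its linearization is given by
\begin{equation}\label{lin}
\begin{pmatrix}F'(U)h\\-\widetilde{F'(U)h}\end{pmatrix}
=(JH+V_U-D)\begin{pmatrix}h\\ \tilde h\end{pmatrix},
\end{equation}
\[
J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
V_U=\sigma\begin{pmatrix}2U\tilde U&U^2\\-\tilde U^2&-2U\tilde U\end{pmatrix}.
\]

\begin{rema}
As in \cite{BGR}, the tori are not of full dimension: the sequence
$(n_j)$ is very sparse. We make no claim about their stability.
\end{rema}

\section{Construction of the approximate tori}

We first treat one circle. Since the amplitude is small, a fixed point
argument can replace the minimization of \cite{Th}.

\begin{prop}\label{propring}
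Let $n$ be large, $0<\kappa\le n^{-10}$, and $\zeta\in\mathbb C$ with
$\dist(\zeta,[1,2])<\frac12$. Set $\nu=\sigma\kappa\zeta$ and
$a=(\kappa\zeta/c_n)^{1/2}$. There is $Q\in\HH^2$, holomorphic in
$\zeta$, such that
\[
LQ=nQ,\qquad (H-2n-d-\nu)Q+\sigma Q^2\tilde Q=0,
\]
and $\tilde Q=\overline Q$ for real $\zeta$. Moreover
\begin{equation}\label{estQ}
\|Q-a\psi_n\|_{\HH^2}\lesssim n^4\kappa^{3/2},\quad
\|Q\|_{L^\infty}\lesssim\kappa^{1/2},\quad
\|Q\|_{L^\infty(|x|\le\sqrt n/2)}\lesssim\e^{-\sqrt n/16}.
\end{equation}
In particular $\|Q\|_{\HH^2}^2\lesssim n^3\kappa$.
\end{prop}

\begin{proof}
On $\{L=n\}\cap\psi_n^\perp$ we have $H\ge2n+d+2$. Let $\mathcal R$ be
the projection on this space followed by $(H-2n-d-\nu)^{-1}$. Its norm
from $L^2$ to $\HH^2$ is $O(n)$. Write $Q=z^{1/2}f$, with $f=\psi_n+y$
and $y\perp\psi_n$. The equation becomes
\[
z=\kappa\zeta\Big(\int f^2\tilde f\,\overline{\psi_n}\Big)^{-1},\qquad
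y=-\sigma z\,\mathcal R(f^2\tilde f).
\]
On the ball $\|y\|_{\HH^2}\le n^2\kappa$ we have
$z=a^2(1+O(n^{5/2}\kappa))$. The last right hand side is then
$O(n^{3/2}\kappa)$, with Lipschitz constant $O(n^2\kappa)$. The
contraction principle gives all the assertions except the third estimate.

For this one, let $g=(\frac34\sqrt n-r)_+$. Multiply the equation by
$\e^{2g}\overline Q$, integrate, and take the real part. Since
$|\nabla g|\le1$ and $LQ=nQ$,
\[
\int\big((n/r-r)^2-6\big)\e^{2g}|Q|^2\le0 .
\]
We have $(n/r-r)^2\ge n/3$ where $g>0$. Hence
$\|Q\|_{L^2(r\le\sqrt n/2)}\lesssim\e^{-\sqrt n/4}$. We conclude by
applying, on balls of radius one, the inequality
\begin{equation}\label{GN}
\|f\|_{L^\infty}\lesssim\|f\|_{L^2}^{1/4}\|f\|_{H^2}^{3/4}.\qedhere
\end{equation}
\end{proof}

We turn to the linearized operator, which acts on
$\mathcal X=L^2\oplus L^2$. A \emph{mode} $\mu=(\sg,m,E)$ is a nonzero
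joint eigenspace $\{J=\sg,\ L=\sg m,\ H=E\}$, and $\Pi_\mu$ is the
projection on it. We have $E\in2|m|+d+2\N$, and the dimension of $\mu$ is
at most $1+(E-2|m|-d)/2$. The norm
\[
\|X\|_*=\max\Big(\|X\|,\ \sup_\mu E^{1/24}\|X\Pi_\mu\|,\
\sup_\mu E^{1/24}\|\Pi_\mu X\|\Big)
\]
is submultiplicative. H.~Koch and D.~Tataru \cite{KT} proved that, for
$d=2,3$, $Hf=Ef$ implies $\|f\|_{L^4}\lesssim E^{-1/24}\|f\|_{L^2}$.
Thus, for a matrix $V$ of functions of $x$,
\begin{equation}\label{mult}
\|V\|_*\lesssim\|V\|_{L^\infty}+\|V\|_{L^4}.
\end{equation}

Set $S(f,g)=(g\circ\vartheta,f\circ\vartheta)$ and
$\mathcal C(f,g)=(\bar f\circ\vartheta,\bar g\circ\vartheta)$. An
operator $X=\sum X_k\e^{ik\cdot\ph}$, depending on $\xi$, is called
\begin{itemize}
\item \emph{admissible} if $[J,X_k]=[k]X_k$ and
$[L,X_k]=(k\cdot\bn)X_k$;
\item \emph{real} if the $X_k$ commute with $\mathcal C$ for real $\xi$;
\item \emph{even} or \emph{odd} if $SX(-\ph)S=X(\ph)$ or $-X(\ph)$.
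\end{itemize}
It is \emph{Hamiltonian} if it is admissible, real, odd, and $JX$ is
self-adjoint for real $(\ph,\xi)$. It is \emph{canonical} if it is
invertible, admissible, real, even, and $X^*JX=J$ for real $(\ph,\xi)$.
If $U$ is admissible and real, then $V_U$ is Hamiltonian.

We now attach the modes to the circles. The $n_j$ will be large, with
$2n_{j-1}+d<n_j$. A \emph{labelling} is a map
$\iota(m,E)\in\{1,\dots,b\}$ such that $\iota(n_j,2n_j+d)=j$ and
$\iota(m,E)=b$ for $E\ge n_b$. For a mode $\mu$ with label $\iota$, set
\[
p_\mu=\sg(m-n_\iota),\qquad e_\mu=\sg(E-2n_\iota-d)\in2\Z .
\]
Let $G(\ph)$, $\EE$ and $\hat\nu$ act on $\mu$ as the scalars
$\e^{i\sg\ph_\iota}$, $e_\mu$ and $\sg\nu_\iota$. A \emph{block} $\alpha$
is the sum of the modes with given values $(p_\alpha,e_\alpha)$ of
$(p_\mu,e_\mu)$. An operator $X$ is admissible if and only if the
$(\alpha,\beta)$ entry of $(G^{-1}XG)_k$ vanishes unless
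\begin{equation}\label{select}
[k]=0,\qquad p_\alpha-p_\beta=k\cdot\bn .
\end{equation}

\begin{lemm}\label{lemblocks}
$(i)$ A block contains at most $2b$ modes, and the ratio of their
energies is $O(n_b)$.

$(ii)$ A block with $|e|>2n_b$ is a single mode, with label $b$,
$\sg=\operatorname{sgn}e$ and $E>|e|$.

$(iii)$ $J$ is scalar on all blocks but at most $2n_b+1$, and these have
dimension at most $2b$.

$(iv)$ The block $(0,0)$ is spanned by the vectors $(\psi_{n_j},0)$ and
$(0,\overline{\psi_{n_j}})$, $1\le j\le b$.
\end{lemm}

\begin{proof}
In a given block a mode is determined by $(\sg,\iota)$, since
$m=n_\iota+\sg p$ and $E=2n_\iota+d+\sg e$. This gives $(i)$, $(ii)$ and
$(iv)$. Moreover $\sg(e-2p)=E-2m-d\ge0$. If both signs occur, then all
the modes of the block satisfy $E=2m+d$ and $m\ge0$. So they have
dimension one, $e=2p$, and $|p|\le n_b$.
\end{proof}

A \emph{normal form} is a block diagonal operator $Z$, independent of
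$\ph$, such that $GZG^{-1}$ is Hamiltonian. Then
\begin{equation}\label{defN}
G^{-1}(JH+GZG^{-1}-D)G=N-D,\qquad N=\EE-\hat\nu+Z.
\end{equation}
For real $\xi$, the restriction $N_\alpha$ is self-adjoint whenever $J$
is scalar on $\alpha$. We always assume $\|Z\|_*\le c_0$ and
$\kappa_j\le c_0$, where $c_0$ is a small absolute constant. In
particular $\|N-\EE\|\le\frac18$.

Let $\Gamma\ge1$, and $k\ne0$ with $[k]=0$. We use the following
conditions.
\begin{itemize}
\item[$(M_0)$] On the block $(0,0)$, the map $N:\ker(S-1)\to\ker(S+1)$
has an inverse of norm at most $\Gamma$.
\item[$(M_1)$] $\|(N_\alpha-q-k\cdot\omega)^{-1}\|\le\Gamma$ for every
block $\alpha$ and every $q\in2\Z$.
\item[$(M_2)$] If $p_\alpha-p_\beta=k\cdot\bn$, the map
$X\mapsto N_\alpha X-XN_\beta-(k\cdot\omega)X$ has an inverse of norm at
most $\Gamma$.
\end{itemize}
Condition $(M_2)$ holds with $\Gamma=2$ for the pairs such that
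$|e_\alpha-e_\beta-k\cdot\omega|\ge1$. The other pairs are called
\emph{resonant}. All three conditions persist, with $2\Gamma$, if $N$ and
$k\cdot\omega$ change by at most $1/(8\Gamma)$.

For a compact set $\Lambda\subset[1,2]^b$, $\frac12\le w\le1$ and
$\rho\le\frac12$, let
\[
\OO(w,\rho,\Lambda)=\{(\ph,\xi)\text{ complex}:\
|\operatorname{Im}\ph_j|<w,\ \dist(\xi,\Lambda)<\rho\}.
\]
Functions on $\OO$ are holomorphic, and their norms include a supremum
over $\OO$.

\begin{defi}\label{defapp}
An approximate torus with error $\eps$ on $\OO$ is a triple $(U,\Phi,Z)$
with $U$ admissible and real, $\Phi$ canonical and $Z$ a normal form,
such that $\|U\|_{\HH^2}$, $\|\Phi-I\|_*$ and $\|Z\|_*$ are less than
$c_0$, $\Phi$ preserves the domain of $H$, and
\begin{equation}\label{conj}
(JH+V_U-D)\Phi=\Phi(JH+GZG^{-1}+R-D),
\end{equation}
where $R$ is Hamiltonian and $\|F(U)\|_{L^2}+\|R\|_*\le\eps$.
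\end{defi}

In the next two propositions $C$ depends only on $b$, the number
$\lambda$ is large in terms of $b$, and $\Theta=\Gamma\lambda n_b$. By
Cauchy's estimate, a condition which holds on $\Lambda$ for
$|k|\le\lambda^2$ still holds, with $2\Gamma$, for
$\dist(\xi,\Lambda)<\rho\Theta^{-3}$. We denote by $\langle R\rangle$
the block diagonal part of $(G^{-1}RG)_0$. It is an average of conjugates
of $R$ by unitary operators which are scalar on each mode. Hence
$\|\langle R\rangle\|_*\le\|R\|_*$.

\begin{prop}\label{propred}
Let $Z$ be a normal form and $R$ be Hamiltonian on $\OO(w,\rho,\Lambda)$.
Assume $(M_2)$ on $\Lambda$ for $|k|\le\lambda^2$, and
$\Theta^C\|R\|_*\le1$. Set $Z^+=Z+\langle R\rangle$. On
$\OO(w-4/\lambda,\rho\Theta^{-3},\Lambda)$ there are a canonical operator
$\e^X$, preserving the domain of $H$, and a Hamiltonian operator $R^+$
such that
\[
(JH+GZG^{-1}+R-D)\e^X=\e^X(JH+GZ^+G^{-1}+R^+-D),
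\]
\[
\|X\|_*\le\Theta^C\|R\|_*,\qquad
\|R^+\|_*\le\Theta^C(\|R\|_*+\e^{-2\lambda})\|R\|_* .
\]
Suppose that $\Pi^\perp=1_{H>M}$ commutes with $Z$ and that
$R=\Pi^\perp R\Pi^\perp$. Then $(M_2)$ is needed only for the
restriction of $N$ to the range of $\Pi^\perp$, and $X$,
$\langle R\rangle$, $R^+$ have the same property as $R$.
\end{prop}

\begin{proof}
Let $R'=G^{-1}RG$. For $|k|\le\lambda^2$ we solve
\begin{equation}\label{hom}
[N,X'_k]-(k\cdot\omega)X'_k=\delta_{k,0}\langle R\rangle-R'_k .
\end{equation}
For an operator $Y$, let $Y^{(q)}$ consist of its entries with
$e_\alpha-e_\beta=q$. It is a Fourier coefficient of the $\pi$-periodic
function $t\mapsto\e^{it\EE}Y\e^{-it\EE}$, so
$\|Y^{(q)}\|_*\le\|Y\|_*$. Let $q_0$ be an even integer nearest to
$k\cdot\omega$. Equation \eqref{hom} splits into its part $q=q_0$ and
the rest.

On $\{Y^{(q_0)}=0\}$, the inverse of $Y\mapsto[\EE,Y]-(k\cdot\omega)Y$
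is $Y\mapsto\int_0^\pi f(t)\e^{it\EE}Y\e^{-it\EE}\,dt$, where
\[
\|f\|_{L^2}^2\lesssim\sum_{q\ne q_0}|q-k\cdot\omega|^{-2}\lesssim1.
\]
Its norm for $\|\cdot\|_*$ is therefore bounded by an absolute constant.
As $c_0$ is small, a Neumann series allows us to replace $\EE$ by $N$.

For $k=0$, the part $q_0=0$ of the right hand side vanishes by
\eqref{select}, and we take $X_0'^{(0)}=0$. For $k\ne0$, the part $q_0$
maps each block $(p,e)$ to the single block $(p+k\cdot\bn,e+q_0)$. We
solve block by block with $(M_2)$. By Lemma \ref{lemblocks} $(i)$, this
costs a factor $C\Gamma n_b$ in the norm $\|\cdot\|_*$.

Set $X=G\big(\sum_{|k|\le\lambda^2}X'_k\e^{ik\cdot\ph}\big)G^{-1}$. Since
$\|R'_k\|_*\lesssim\e^{-w|k|}\|R\|_*$, it satisfies the stated bound. By
uniqueness in \eqref{hom}, $X$ is holomorphic, admissible, real and
even, and $JX$ is skew-adjoint for real $(\ph,\xi)$. Thus $\e^X$ is
canonical. It preserves the domain of $H$, because $[JH,X]$ is bounded
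by \eqref{hom}.

Let $R^>$ be the contribution to $R$ of the $R'_k$ with $|k|>\lambda^2$.
On the smaller strip,
$\|R^>\|_*\le C\lambda^b\e^{-2\lambda}\|R\|_*$. By construction
\[
Y:=[JH+GZG^{-1}-D,X]=G\langle R\rangle G^{-1}-R+R^>.
\]
Therefore
\[
R^+=R^>+\int_0^1(\e^{-tX}Y\e^{tX}-Y)\,dt+(\e^{-X}R\e^X-R),
\]
and the estimate follows. The last assertion is read on these formulas.
\end{proof}

\begin{prop}\label{propnewton}
Let $(U,\Phi,Z)$ be an approximate torus with error
$\eps\le\e^{-\lambda}$ on $\OO(w,\rho,\Lambda)$. Assume $(M_0)$, and
$(M_1)$ for $|k|\le\lambda^2$, on $\Lambda$. Then there is an admissible
real function $h$ on $\OO(w-8/\lambda,\rho\Theta^{-3},\Lambda)$ such that
\[
\|h\|_{\HH^2}\le\Theta^C\e^{-\lambda},\qquad
\|F(U+h)\|_{L^2}\le\Theta^C\e^{-2\lambda}.
\]
\end{prop}

\begin{proof}
Let $f=(F(U),-\widetilde{F(U)})$ and $g=G^{-1}\Phi^{-1}f$. Then
$Sg(-\ph)=-g(\ph)$. The coefficient $g_k$ vanishes unless $[k]=0$, and it
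lies in the blocks with $p=k\cdot\bn$. In these blocks we solve
$(N-k\cdot\omega)v_k=-g_k$ for $|k|\le\lambda^2$. For $k\ne0$ we use
$(M_1)$. For $k=0$, the operator $N$ is invertible on the blocks with
$e\ne0$, and on the block $(0,0)$ we use $(M_0)$.

The function $v=\sum v_k\e^{ik\cdot\ph}$ satisfies $Sv(-\ph)=v(\ph)$.
Hence $y=\Phi Gv$ has the form $(h,\tilde h)$, with $h$ admissible and
real. By \eqref{defN} and \eqref{conj},
\[
(JH+V_U-D)y+f=\Phi G\sum_{|k|>\lambda^2}g_k\e^{ik\cdot\ph}+\Phi RGv .
\]
On the strip of width $w-4/\lambda$ we have
$\|y\|_{L^2}\le\Theta^C\e^{-\lambda}$, and the right hand side is bounded
by $\Theta^C\e^{-2\lambda}$ in $L^2$. On the strip of width
$w-8/\lambda$, Cauchy's estimate bounds $Dy$, and then the equation
bounds $Hy$. We conclude with \eqref{lin} and Taylor's formula.
\end{proof}

Next we estimate the set of bad parameters for large $k$. Some blocks
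are not self-adjoint, so we use a theorem of A.~Parusi\'nski and
A.~Rainer \cite[Theorem 1]{PR}: \emph{if a monic polynomial of degree $l$
has coefficients in $C^{l}([1,2])$, then any continuous root is
absolutely continuous, and the $L^1$ norm of its derivative is bounded
in terms of $l$ and of the $C^l$ norms of the coefficients.}

\begin{prop}\label{propmeas}
Let $Z$ be a normal form defined and smooth for $\xi\in[1,2]^b$. Assume
that $\|\partial_{\xi_j}^lZ\|\le C_0$ for $j<b$ and $l\le2b$, and that
$Z_\alpha$ is self-adjoint except on $P$ fixed blocks. There are
$\tau=\tau(b)$, and $K_0$, $C'$ depending only on
$b,C_0,\kappa_1,\dots,\kappa_{b-1}$, with the following property. If
$K\ge K_0$, then outside an open set of measure at most $C'(P+1)/K$,
conditions $(M_1)$ and $(M_2)$ hold for $K<|k|\le3K$ with
$\Gamma=(Kn_b)^\tau$.
\end{prop}

\begin{proof}
There is nothing to prove if $b=1$. Since $[k]=0$, there is $j<b$ with
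$|k_j|\ge K/2b$. We fix $j$, consider the corresponding $k$, and work on
a segment parallel to the axis $\xi_j$. Fubini's theorem will give the
result. Let $T=K\kappa_j/8b$, which exceeds $C_0+1$ if $K_0$ is large.
Then $|\partial_{\xi_j}(k\cdot\omega)|\ge4T$.

The ordered eigenvalues of the self-adjoint blocks $N_\alpha$ are
$T$-Lipschitz. The other blocks have dimension at most $2b$, and their
eigenvalues can be labelled continuously on the segment
\cite[II.5.2]{Ka}. By the theorem above, applied to $N_\alpha-e_\alpha$,
the sum of the moduli of their derivatives has $L^1$ norm at most $C'P$.
Let $Y$ be the set where the uncentered maximal function of this sum is
at most $T$. Its complement has measure at most $C'P/T$, and all the
eigenvalues are $T$-Lipschitz on $Y$. Consequently, if $z$ and $z'$ are
eigenvalues or constants,
\begin{equation}\label{meas}
\big|\{\xi_j\in Y:\ |z-z'-k\cdot\omega|<\eta\}\big|\le\eta .
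\end{equation}

Let $\eta_1=K^{-b-2}$, $E_*=(4/\eta_1)^{24}+20Kn_b$ and
$\eta_2=K^{-b-1}E_*^{-2d}$. We impose
\begin{align}
\dist(k\cdot\omega+c\nu_b,2\Z)&\ge\eta_1
\quad\text{for }c\in\{-1,0,1\},\label{c1}\\
|z-z'-k\cdot\omega|&\ge\eta_2,\label{c2}
\end{align}
where $z$, $z'$ run over the eigenvalues of the blocks with
$|e|\le2E_*$ and over the even integers of $[-4E_*,4E_*]$. There are
$O(K^{b+1})$ relevant conditions in \eqref{c1} and $O(K^bE_*^{2d})$ in
\eqref{c2}. By \eqref{meas}, they remove from $Y$ a set of measure
$O(1/K)$.

If $|e_\alpha|\ge E_*$, Lemma \ref{lemblocks} $(ii)$ gives
$\|N_\alpha-e_\alpha+\sg\nu_b\|\le\eta_1/4$, so that \eqref{c1} implies
$(M_1)$ for $\alpha$. If a resonant pair has one member with $|e|>2E_*$,
then both members have $|e|\ge E_*$ and the same sign $\sg$, and
\eqref{c1} implies $(M_2)$. In the remaining cases we use \eqref{c2}. We
diagonalize the self-adjoint blocks and apply Cramer's rule to the
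others. The inverses are then bounded by $CE_*^d\eta_2^{-4b^2}$.
\end{proof}

The last ingredient says that an approximate torus is small far from the
origin.

\begin{lemm}\label{lemdecay}
Let $(U,\Phi,Z)$ be an approximate torus with error $\eps\le1$ on
$\OO(w,\rho,\Lambda)$, and assume that $\Pi=1_{H\le M}$ commutes with
$Z$. For $w'<w$, $l\in\N$ and $n\ge1$ we have, on $\OO(w',\rho,\Lambda)$,
\[
\|1_{|x|\ge\sqrt n/2}\,U\|_{L^2}+\|1_{|x|\ge\sqrt n/2}\,\Phi\Pi\|
\le C''(n^{-l}+\eps),\qquad \|[JH,\Phi]\|\le C'',
\]
where $C''$ depends only on $\bn$, $M$, $l$ and $w-w'$.
\end{lemm}

\begin{proof}
Equation \eqref{conj} reads
\begin{equation}\label{conj2}
[JH,\Phi]=(D\Phi)-V_U\Phi+\Phi(GZG^{-1}+R),
\end{equation}
which gives the second bound. For $Y=\Phi\Pi$ it gives
$HY=\mathcal PY+O(\eps)$, where
\[
\mathcal PY=J\big(DY-V_UY+Y(JH+GZG^{-1})\Pi\big).
\]
The map $\mathcal P$ commutes with left multiplication by
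$\langle x\rangle$, and it is bounded from a strip to any smaller strip.
Iterating, $Y=(H^{-1}\mathcal P)^lY+O(\eps)$. The operators
$\langle x\rangle^{t+2}H^{-1}\langle x\rangle^{-t}$ are bounded on $L^2$,
so $\langle x\rangle^{2l}(H^{-1}\mathcal P)^lY$ is bounded. This proves
the estimate for $\Phi\Pi$. For $U$ we argue in the same way with
$HU=DU-\sigma(U\tilde U)U+F(U)$.
\end{proof}

\section{Quasi-periodic solutions}

We add the circles one at a time. A \emph{family of order $b$} consists
of numbers $(n_j,\kappa_j)_{j\le b}$, a labelling, a compact set
$\Lambda_b\subset[1,2]^b$, a width $w>\frac12$, and approximate tori
$(U_i,\Phi_i,Z_i)$ with errors $\eps_i\to0$ on
$\OO(w,\rho_i,\Lambda_b)$, with the following properties.
\begin{itemize}
\item[(a)] $\log\rho_i=o(\log\eps_i)$, and the three norms of Definition
\ref{defapp} stay below a constant less than $c_0$.
\item[(b)] For $\xi\in\Lambda_b$ there is $U^{(b)}$ with
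$\|U_i-U^{(b)}\|_{\HH^2}\le\eps_i^{1/2}$ on the strip. In particular
$F(U^{(b)})=0$.
\item[(c)] On $\Lambda_b$, $Z_i$ coincides with a smooth normal form
$\hat Z_i$ defined on $[1,2]^b$. We have $\sup_i\|\hat Z_i\|_*<c_0$, and
$(\hat Z_i)$ is bounded in $C^l$ for every $l$.
\item[(d)] For every $K$ there is $\Gamma$ such that, for large $i$,
$Z_i$ satisfies $(M_0)$, and $(M_1)$, $(M_2)$ for $|k|\le K$, on
$\Lambda_b$. Moreover $k\cdot\nu\notin\Z$ on $\Lambda_b$ for all
$k\in\Z^b\setminus\{0\}$.
\end{itemize}
The family of order $0$ is $(U_i,\Phi_i,Z_i)=(0,I,0)$, with
$\eps_i=2^{-i}$, $\rho_i=\frac12$, $w=1$ and $|\Lambda_0|=1$.

\begin{prop}\label{propadd}
Consider a family of order $b\ge0$, and let $\delta'>0$, $l\in\N^*$.
There is a family of order $b+1$ with the same $(n_j,\kappa_j)_{j\le b}$
such that
\[
\Lambda_{b+1}\subset\Lambda_b\times[1,2],\qquad
|\Lambda_{b+1}|\ge|\Lambda_b|-\delta',\qquad a_{b+1}\le\delta'.
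\]
For $\xi\in\Lambda_{b+1}$ and real $\ph$, the difference
$Y=U^{(b+1)}-U^{(b)}$ satisfies
\begin{equation}\label{incr}
\|Y\|_{\HH^{2l}}\le\delta',\qquad
\|Y-a_{b+1}\e^{i\ph_{b+1}}\psi_{n_{b+1}}\|_{L^2}\le a_{b+1}^2 .
\end{equation}
\end{prop}

\begin{proof}
We write $n$, $\kappa$, $\zeta$, $a$ for $n_{b+1}$, $\kappa_{b+1}$,
$\xi_{b+1}$, $a_{b+1}$, and $\nu=\sigma\kappa\zeta$. We write
$k=(k',\ell)\in\Z^b\times\Z$, and $\bn'$, $\nu'$, $\omega'$ for the
vectors of the given family. If $k\ne0$ and $[k]=0$, then
\begin{equation}\label{komega}
k'\ne0,\qquad k\cdot\omega=2k\cdot\bn+k'\cdot\nu'+\ell\nu .
\end{equation}
When $b=0$ there is no such $k$, and we take $M=0$ below.

\smallskip
\emph{Step 1: choice of the constants.}
Let $C_0=1+\sup_i\|\hat Z_i\|_{C^{2b+2}}$, and let $\tau$, $K_0$, $C'$ be
given by Proposition \ref{propmeas} for $b+1$ circles. They do not depend
on $n$, $\kappa$ or the new labelling. Fix $K_*\ge K_0$ with
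$C'(2n_b+2)/K_*\le\delta'/8$.

By (d) there is $\gamma\in(0,1)$ such that, on $\Lambda_b$ and for large
$i$, the old conditions $(M_0)$, $(M_1)$, $(M_2)$ hold for
$|k'|\le K_*$ with $\Gamma=1/\gamma$, and
\begin{equation}\label{gamma}
\dist(k'\cdot\nu',\Z)\ge\gamma\quad\text{for }0<|k'|\le K_* .
\end{equation}
Fix $M\ge5n_b$ with $M^{-1/24}\le\gamma/20$. A mode is \emph{low} if
$E\le M$ and \emph{high} otherwise. Let $\Pi=1_{H\le M}$ and
$\Pi^\perp=I-\Pi$.

We shall fix a large integer $A$, depending on $b$ and $l$, and then a
large integer $B$. Last, we take $i$ large and set
\[
n=\lfloor\eps_i^{-1/(5AB)}\rfloor,\qquad\kappa=n^{-A},\qquad
(U,\Phi,Z)=(U_i,\Phi_i,Z_i).
\]
Thus $\eps_i\le\kappa^{5B}$, and $\rho_i=n^{-o(1)}$ by (a). From now on
$O(\cdot)$, $o(\cdot)$ and $\lesssim$ refer to $i\to\infty$, and
exponents denoted by $C$ depend only on $b$.

The low modes keep their labels, and all high modes get the label $b+1$.
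By Lemma \ref{lemblocks} $(ii)$, each high mode was a block by itself,
with label $b$. So $Z$ and $\hat Z_i$ remain normal forms, the operator
$GZG^{-1}$ is unchanged, and $\|Z\Pi^\perp\|\le\gamma/20$. Each new block
is the sum of a \emph{low part}, which is zero or an old block, and of a
\emph{high part}, on which $\hat Z_i$ is self-adjoint.

We can thus apply Proposition \ref{propmeas} to $\hat Z_i$ with
$P=2n_b+1$ and $K=K_*,3K_*,9K_*,\dots$. We get a compact set
$\Lambda'\subset\Lambda_b\times[1,2]$, with
$|\Lambda'|\ge|\Lambda_b|-\delta'/4$, on which
\begin{equation}\label{middle}
(M_1)\text{ and }(M_2)\text{ hold for }K_*<|k|\le n^2
\text{ with }\Gamma=n^{3\tau}.
\end{equation}

\smallskip
\emph{Step 2: superposition.}
Let $Q$ be given by Proposition \ref{propring}. Set
$Q'=\e^{i\ph_{b+1}}Q$, so that $F(Q')=0$, and $U'=U+Q'$. Shrink $w$
slightly. By Lemma \ref{lemdecay}, $U$ and $\Phi\Pi$ are
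$O(\kappa^{5B})$ in $L^2(|x|\ge\sqrt n/2)$. By \eqref{GN}, $U$ is
$O(\kappa^{5B/4})$ in $L^\infty$ of this region. In the complement, $Q$
is exponentially small. Hence, with \eqref{mult},
\[
\|F(U')\|_{L^2}+\|V_{U'}-V_U-V_{Q'}\|_*\lesssim\kappa^{5B/4}.
\]
For the same reasons,
\[
\|V_{Q'}\Phi\Pi\|_*\lesssim\|1_{|x|<\sqrt n/2}V_{Q'}\|_*
+M^{1/24}\|V_{Q'}\|_*\|1_{|x|\ge\sqrt n/2}\Phi\Pi\|
\lesssim\kappa^{5B/4}.
\]
The operator $X=\Phi^{-1}V_{Q'}\Phi$ is Hamiltonian, so
$X(\ph,\xi)=JX(\bar\ph,\bar\xi)^*J$. The bound on $X\Pi$ therefore holds
for $\Pi X$ as well. We conclude that $(U',\Phi,Z)$ satisfies
\eqref{conj} with the remainder $W+O(\kappa^{5B/4})$, where
\[
W=\Pi^\perp\Phi^{-1}V_{Q'}\Phi\,\Pi^\perp,\qquad
\|W\|_*\lesssim n^3\kappa .
\]

\smallskip
\emph{Step 3: elimination of $W$.}
Suppose that $Z$ is changed on the high modes by $O(n^3\kappa)$. If $A$
is large, \eqref{middle} persists with $2n^{3\tau}$. We also have
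\begin{equation}\label{high}
\|(N-\EE)\Pi^\perp\|\le\gamma/10 .
\end{equation}
By \eqref{komega} and \eqref{gamma}, it follows that $(M_1)$ and $(M_2)$
hold for the high parts when $|k|\le K_*$, with $\Gamma=2/\gamma$.

So we can apply the last part of Proposition \ref{propred} $2B$ times on
$\Lambda'$, starting from $(Z,W)$, with $\lambda=5B\log(1/\kappa)$. Each
time $\Theta\le n^C$. If $A$ is large, after $t$ steps the remainder is
at most $\kappa^{3(t+1)/4}$ and the radius is at least $n^{-C(t+1)}$.
The width decreases by $o(1)$, and the term $O(\kappa^{5B/4})$ keeps its
size under these conjugations. We obtain an approximate torus
$(U',\Phi',Z')$ with error $\kappa^B$ and radius $n^{-CB}$, where
\begin{equation}\label{Zprime}
Z'-Z=\Pi^\perp(Z'-Z)\Pi^\perp=\langle W\rangle+O(\kappa^{3/2}).
\end{equation}

We extend the normal forms to the cube by the following rule. Suppose
that $\langle R\rangle$, holomorphic within distance $\rho$ of the
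current parameter set, is added to $Z$. Then we add
$\chi\langle R\rangle$ to $\hat Z$, where the cutoff $\chi$ equals $1$ on
this set and is supported within distance $\rho/2$ of it. For a standard
choice of $\chi$, and every $l'$,
\begin{equation}\label{ext}
\|\chi\langle R\rangle\|_{C^{l'}}\le C_{b,l'}\,\rho^{-l'}\|R\|_* .
\end{equation}
If $A$ is large, the present step changes $\hat Z$ by $o(1)$ in
$C^{2b+2}$.

\smallskip
\emph{Step 4: the divisors of low order.}
We claim that there is $C_1$, independent of $B$ and $i$, such that $Z'$
satisfies $(M_0)$, and $(M_1)$, $(M_2)$ for $|k|\le K_*$, with
$\Gamma=\kappa^{-C_1}$, on a compact set $\Lambda''\subset\Lambda'$ with
$|\Lambda'\setminus\Lambda''|\le\delta'/4$. Let $N'$ be associated with
$Z'$. It commutes with $\Pi$, so low and high parts can be treated
separately. On the low parts it equals the old operator $N$, which does
not depend on $\zeta$. The conditions $(M_1)$, $(M_2)$ which involve only
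high parts were checked in Step 3. We shall use that, on modes $\mu$ with
$E\ge n$,
\begin{equation}\label{far}
\|(\Phi-I)\Pi_\mu\|+\|\Pi_\mu(\Phi^{-1}-I)\|=o(1),
\quad\text{while}\quad\|V_{Q'}\|\lesssim\kappa .
\end{equation}

$\bullet$ \emph{Condition $(M_0)$.} On the low part it is the old
condition. The high part is spanned by $v_+=(\psi_n,0)$ and $v_-=Sv_+$.
We have $Zv_\pm=\pm z_0v_\pm$ for some scalar $z_0$. Take the diagonal
entry of \eqref{conj2} at $v_+$ and average in $\ph$. The terms
$[JH,\Phi]$ and $D\Phi$ give zero, so that
\[
|z_0|(1-o(1))\lesssim\sup_\ph\|V_U^*v_+\|+\eps_i=o(\kappa).
\]
The last bound holds because $U$ is small for $|x|\ge\sqrt n/2$ and
$\psi_n$ is small elsewhere. By \eqref{estQ} and \eqref{far},
\[
\big(\langle W\rangle(v_++v_-),v_+\big)
=\sigma\int\big(2|Q|^2|\psi_n|^2+Q^2\overline{\psi_n}^{\,2}\big)+o(\kappa)
=3\nu+o(\kappa).
\]
Taking $-\hat\nu$ into account, we find
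$N'(v_++v_-)=(2\nu+o(\kappa))(v_+-v_-)$. This proves $(M_0)$.

$\bullet$ \emph{Two low parts in $(M_2)$.} Here
$p_\alpha-p_\beta=O(1)$, so \eqref{select} forces $\ell=0$. This is an
old condition.

$\bullet$ \emph{One low part and $\ell=0$.} Condition $(M_1)$ is an old
one. Condition $(M_2)$ between a low and a high part follows from the old
$(M_1)$ for $\pm k'$ and from \eqref{high}.

$\bullet$ \emph{One low part and $\ell\ne0$.} In $(M_1)$, only $O(1)$
values of $q$ need to be considered. The eigenvalues of the matrix to be
inverted have the form
\begin{equation}\label{form}
f(\xi_1,\dots,\xi_b)+c\nu+o(\kappa),\qquad c\in\Z\setminus\{0\},
\end{equation}
with $c=-\ell$.

Consider now $(M_2)$ for a resonant pair, with $\alpha$ low and $\beta$
high. The other order is symmetric. We have $p_\beta=-\ell n+O(1)$ and
$e_\beta=-2\ell n+O(1)$. So $\beta$ consists of one or two modes
$\mu=(\sg,m,E)$, with
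\[
m=\ell'n+O(1),\qquad E=2\ell'n+O(1),\qquad
\ell'=1-\sg\ell\in\{0,2,3,\dots\}.
\]
These modes have dimension $O(1)$. As $\ell'\ne1$, they lie away from the
new circle, and we claim that
\begin{equation}\label{away}
\|V_{Q'}\Phi\Pi_\mu\|=o(\kappa).
\end{equation}
Indeed $|Q|^2=o(\kappa)$ outside $\{\frac12\sqrt n\le r\le\frac65\sqrt n\}$
by \eqref{estQ}. It is enough to see that $\Phi v$ has mass $o(1)$ in
this region, for a unit vector $v$ of $\mu$. If $\ell'=0$, this holds
because $\Phi v$ is bounded in $\HH^2$ by Lemma \ref{lemdecay}. If
$\ell'\ge2$, it follows from \eqref{far} and from
$\int(m/r-r)^2|v|^2\le E-2m=O(1)$.

By \eqref{Zprime} and \eqref{away}, $N'_\beta$ is within $o(\kappa)$ of
the self-adjoint matrix which equals $e_\beta-\sg\nu+Z\Pi_\mu$ on each
$\mu$. Hence the eigenvalues of the map in $(M_2)$ are
\[
z_\alpha-(e_\beta-\sg\nu+z_\mu)-k\cdot\omega+o(\kappa),
\]
where $z_\alpha$ and $z_\mu$ are eigenvalues of $N_\alpha$ and of $Z$ on
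$\mu$. The coefficient of $\nu$ is $\sg-\ell=\sg\ell'$. If $\ell'\ge2$,
the eigenvalue has the form \eqref{form}.

If $\ell'=0$, set $k''=k'+\sg\mathbf 1_b$. Then $[k'']=0$,
$|k''|\le K_*$, and $k''$ satisfies \eqref{select} for the two
\emph{old} blocks $\alpha$ and $\mu$. The eigenvalue equals
\[
z_\alpha-\big(\sg(E-\omega_b)+z_\mu\big)-k''\cdot\omega'+o(\kappa).
\]
Its modulus is at least $\gamma/2$. For $k''\ne0$ this is the old
$(M_2)$. For $k''=0$, the two old blocks are distinct and have the same
$p$, so their values of $e$ differ by at least $2$.

In all, there are $O(1)$ expressions \eqref{form}. Choose $\eta>0$ small
and independent of $i$. Outside an open set of measure at most
$\delta'/4$, all the eigenvalues above have modulus at least
$\eta\kappa$. The maps to be inverted have norm $O(1)$, and their
dimension is bounded independently of $B$ and $i$. Cramer's rule proves
the claim.

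\smallskip
\emph{Step 5: the iteration.}
For $t\ge0$, set
\[
\eps'_t=\kappa^{B(3/2)^t},\quad\lambda_t=\log(1/\eps'_t),\quad
\Gamma_t=4\max\big(\kappa^{-C_1},n^{3\tau},(\lambda_t^2n)^\tau\big),\quad
\Theta_t=\Gamma_t\lambda_tn,
\]
and $\rho'_0=n^{-CB}$, $\rho'_{t+1}=\rho'_t\Theta_t^{-6}$. We have
$\log\Theta_t\le C_2\log(1/\kappa)+C\log\lambda_t$, with $C_2$
independent of $B$. Consequently
\begin{equation}\label{loss}
\frac{\log(\Theta_t/\rho'_{t+1})}{\lambda_t}\le
C\Big(\frac1A+\frac{C_2}{B}\Big)+o(1)
\end{equation}
uniformly in $t$. For fixed $n$, the left hand side tends to $0$ as
$t\to\infty$. We take $A$, then $B$, so large that the right hand side is
small in terms of $b$.

We start from $(U',\Phi',Z')$ on $\Lambda''$. At step $t$ we have an
approximate torus with error $\eps'_t$ and radius $\rho'_t$, and we need
the conditions $(M)$ for $|k|\le\lambda_t^2$ with the constant
$\Gamma_t$. Those with $|k|\le n^2$ are provided by \eqref{middle} and
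Step 4. If $\lambda_t^2>n^2$, we apply Proposition \ref{propmeas} to the
current $\hat Z$, with $K=\lambda_t^2/3\le\lambda_{t-1}^2$ and $P=2n+1$,
and we remove the exceptional set. The $\lambda_t$ grow geometrically,
so the total measure removed is $O(n/n^2)=o(1)$.

We then apply Proposition \ref{propnewton} and replace $U$ by $U+h$.
This adds $\Phi^{-1}(V_{U+h}-V_U)\Phi$ to $R$, which becomes
$O(\Theta_t^C\eps'_t)$. Next we apply Proposition \ref{propred} and
replace $\Phi$ by $\Phi\e^X$. By \eqref{loss}, the new error is at most
$\Theta_t^C(\eps'_t)^2\le\eps'_{t+1}$, and $U$, $\Phi$, $Z$ change by at
most $(\eps'_t)^{3/4}$.

The total change from step $t$ on is at most $(\eps'_t)^{1/2}$, which is
much smaller than $1/\Gamma_t$. So every condition, once obtained,
persists with twice its constant. The width decreases by
$\sum12/\lambda_t=o(1)$. By \eqref{ext} and \eqref{loss}, $\hat Z$
changes by $o(1)$ in $C^{2b+2}$, so the bound $C_0$ remains valid and the
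iteration goes on forever. Since $\log\rho'_{t+1}=o(\lambda_t)$ as
$t\to\infty$, the increments \eqref{ext} are summable in every $C^{l'}$.

We intersect all the parameter sets, and remove an open set of small
measure which contains the countably many hyperplanes
$k\cdot(\nu',\nu)\in\Z$, $k\ne0$. This defines $\Lambda_{b+1}$, and
(a)--(d) hold.

It remains to prove \eqref{incr}. We have $Y=Q'+O(\kappa^{B/2})$ in
$\HH^2$, and $a^2\sim\kappa\sqrt n$. With \eqref{estQ}, this gives the
second estimate. Both $U^{(b)}$ and $U^{(b+1)}$ solve \eqref{hull}. Thus
$HU^{(b)}=DU^{(b)}-\sigma(U^{(b)})^2\tilde U^{(b)}$, and by induction
$U^{(b)}$ is bounded in every $\HH^{2l'}$ on smaller strips. Subtracting
the two equations, we get
$\|Y\|_{\HH^{2l'+2}}\lesssim n\|Y\|_{\HH^{2l'}}$ for $l'\ge1$, from one
strip to a smaller one, as long as $\|Y\|_{\HH^{2l'}}\le1$. Hence
$\|Y\|_{\HH^{2l}}\lesssim n^{l+1}\kappa^{1/2}=o(1)$ if $A\ge2l+4$.
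\end{proof}

\begin{proof}[Proof of Theorem \ref{thmfinite}]
Starting from the family of order $0$, apply Proposition \ref{propadd}
repeatedly. To pass from order $j$ to order $j+1$, take
\begin{equation}\label{choice}
l\ge s+j+1,\qquad
\delta'=2^{-j-3}\min\big(\delta,\ \min_{j'\le j}\ \min_\xi a_{j'}\big).
\end{equation}
Let $\Lambda=\Lambda_b$, $\xi\in\Lambda$ and $U=U^{(b)}$. The bounds on
$|\Lambda|$ and on $\|U\|_{\HH^s}$ follow by summation. The function $U$
is real and solves \eqref{hull}, and we have just seen that it is
analytic with values in each $\HH^{2l}$. The frequencies are rationally
independent by (d).

Let us check that $U$ is injective. Since $U^{(j-1)}$ does not depend on
$\ph_j$, \eqref{incr} and \eqref{choice} give
\begin{equation}\label{nonzero}
\|U_{\mathbf 1_j}\|_{L^2}\ge a_j-a_j^2-a_j/4>0 .
\end{equation}
Assume $U(\ph+\ph')=U(\ph)$. Solutions of \eqref{GP} are unique in
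$C(\R;\HH^2)$, and $\ph-\R\omega$ is dense in $\T^b$. Hence
$U(\cdot+\ph')=U$, and \eqref{nonzero} gives $\e^{i\ph'_j}=1$ for
every $j$.
\end{proof}

\section{Almost periodic solutions}

\begin{proof}[Proof of Theorem \ref{thminfinite}]
We continue the previous construction indefinitely, with the choices
\eqref{choice}. Let $\Lambda$ be the set of $\xi\in[1,2]^{\N^*}$ such
that $(\xi_1,\dots,\xi_b)\in\Lambda_b$ for all $b$. It is a decreasing
intersection of compact sets, each of measure at least $1-\delta$. So it
is compact and has measure at least $1-\delta$.

Fix $\xi\in\Lambda$, and view each $U^{(b)}$ as a function on
$\T^{\N^*}$. By \eqref{incr} and \eqref{choice},
\[
\sup_\ph\|U^{(b+1)}(\ph)-U^{(b)}(\ph)\|_{\HH^{s+b}}\le2^{-b-3}\delta .
\]
Thus $U^{(b)}$ converges uniformly, in each $\HH^{s'}$, to a continuous
map $U:\T^{\N^*}\to\mathcal S(\R^d)$ with $\|U\|_{\HH^s}\le\delta$. The
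expansion in the statement is the second estimate of \eqref{incr}.

The frequencies $\omega_1,\dots,\omega_b$ are not modified when circles
are added. Hence, for every $\ph$, the solutions $U^{(b)}(\ph-t\omega)$
of \eqref{GP} converge to $U(\ph-t\omega)$ in $\mathcal S(\R^d)$,
uniformly for $t\in\R$. The limit is therefore a solution. By (d), every
finite subfamily of $(\omega_j)$ is rationally independent, so that
$\ph-\R\omega$ is dense in $\T^{\N^*}$. Finally \eqref{nonzero} holds
for all $j$, and the argument of the previous section shows that $U$ is
injective.
\end{proof}

\end{document}
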